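# Strongly rigid simply connected threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many simply connected projective threefolds, each determined among compact Kähler manifolds, up to complex conjugation, by its integral cohomology ring. Every number field is the field of moduli of one of them. Hence no proper subfield of $\bar{\mathbb Q}$ suffices to realize all homotopy types of simply connected projective manifolds.

## 1. Introduction

### 1.1. Principal results

A compact Kähler manifold $X$ is *strongly rigid* if every compact Kähler manifold homotopy equivalent to $X$ is biholomorphic to $X$ or to its complex conjugate $\bar X$. Most known examples, such as locally symmetric varieties [Si] and Beauville surfaces [Ca], are aspherical and owe their rigidity to the fundamental group.

The simply connected case begins with the theorem of Hirzebruch, Kodaira and Yau [HK, Ya] that a Kähler manifold homeomorphic to $\mathbb P^n$ is $\mathbb P^n$. See [LW] for homotopy equivalence in small dimensions and [Br] for quadrics. All simply connected examples that I know of are Fano manifolds defined over $\mathbb Q$, which raises the question whether there are others.

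In Subsection 4.1 we associate a simply connected smooth projective threefold $X_\Delta$ to each simplicial triangulation $\Delta$ of the sphere with at least five vertices. It is a blow-up of a $\mathbb P^1$-bundle over an extremal elliptic surface.

**Theorem 1.1.1.** *Let $X'$ be a compact Kähler manifold with $H^*(X';\mathbb Z)\cong H^*(X_\Delta;\mathbb Z)$ as graded rings. Then $X'$ is biholomorphic to $X_\Delta$ or to $\bar X_\Delta$.*

This theorem is proved in Subsections 4.2–4.6. No assumption is made on the fundamental group or the characteristic classes of $X'$.

The proof uses several earlier ideas. Blow-ups that record Hodge classes in the cohomology ring go back to Voisin [Vo]. Shimada [Sm] used definite transcendental lattices as topological invariants. Cascini, Schreieder and Tasin [CT, ST] studied extremal contractions through the cubic form. Intersection numbers on the surface are computed by a formula of Degtyarev [De].

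### 1.2. Fields of definition

Every projective manifold is diffeomorphic to one defined over $\bar{\mathbb Q}$; see [PR] for an extension to singular varieties. How far can this field be reduced?

When large fundamental groups are allowed, there are strong obstructions, see [BCG, GJ]. For simply connected manifolds I have found no answer in the literature. The known non-homeomorphic conjugate varieties [Se, Ch, Sc], which are simply connected in [Sc], do not settle the question, because the homotopy type of such a variety might also contain an unrelated variety defined over $\mathbb Q$.

**Theorem 1.2.1.** *For each number field $K\subset\mathbb C$ there is a triangulation $\Delta$ such that $X_\Delta$ is defined over $K$, and an automorphism $\sigma$ of $\mathbb C$ satisfies $X_\Delta^\sigma\cong X_\Delta$ only if it fixes $K$ pointwise.*

**Corollary 1.2.2.** *For a subfield $\Bbbk\subset\mathbb C$, the following are equivalent:*

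1. *every simply connected smooth projective threefold is homotopy equivalent to a smooth projective variety defined over $\Bbbk$;*
2. *$\Bbbk$ contains $\bar{\mathbb Q}$.*

Both statements are proved in Subsection 5.2. In particular, the maximal solvable extension of $\mathbb Q$ is not enough.

Our threefolds are uniruled, and the proof depends on this. Thus it leaves the following question open.

**Problem 1.2.3.** Is there a strongly rigid simply connected manifold of general type?

### 1.3. Contents of the paper

Section 2 introduces the surfaces $S_\Delta$ and lists the results that we quote. In Section 3 we recover $\Delta$ from the intersection lattice of $S_\Delta$ and the classes of certain rational curves. In Section 4 we build these classes into the cohomology ring of $X_\Delta$ and prove Theorem 1.1.1. Section 5 deals with fields of definition.

## 2. Preliminaries

### 2.1. Lattices

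The discriminant group of a nondegenerate lattice $N$ is $\operatorname{discr}N=N^*/N$. The root lattice $\mathbf D_q$, $q\ge5$, has index two in $\mathbb Z^q$. The nonzero element of $\mathbb Z^q/\mathbf D_q\subset\operatorname{discr}\mathbf D_q$ is called the *vector class*. We use the same term for the negative definite version of $\mathbf D_q$.

### 2.2. The surface $S_\Delta$

The references for this subsection are [BHPV] and [Sh]. Elliptic surfaces are relatively minimal and have a distinguished section $E$. The $j$-invariant is normalized so that its special values are $0$ and $1$.

A *triangulation* is a decomposition of the oriented sphere into triangles glued along their sides. It is *simplicial* if it is a simplicial complex. If $\Delta$ has $2k$ triangles, then it has $k+2$ vertices $p$, and their valencies $n_p$ add up to $6k$.

By the Riemann existence theorem, $\Delta$ determines a map $j\colon\mathbb P^1\to\mathbb P^1$ of degree $6k$, up to a change of coordinate in the source, with the following properties:

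- its only critical values are $0,1,\infty$;
- its ramification indices are $3$ over $0$ and $2$ over $1$;
- $j^{-1}[1,\infty]$ is the $1$-skeleton of $\Delta$, and each vertex $p$ is a pole of order $n_p$.

The graph $\Gamma=j^{-1}[0,1]$ is the trivalent graph dual to $\Delta$. We identify its vertices $v$ with the triangles of $\Delta$.

Write $j=g_2^3/(g_2^3-27g_3^2)$ with binary forms $g_2,g_3$ of degrees $2k,3k$. Let $d$ be a form of degree $k+2$ vanishing at the poles. We define $S_\Delta$ as the elliptic surface
$$y^2=4x^3-d^2g_2x-d^3g_3. \tag{2.1}$$
It is simply connected and has $\chi(\mathcal O)=k+1$. Its singular fibers lie over the poles $p$ and have types $\mathrm I^*_{n_p}$. Reversing the orientation of $\Delta$ replaces $S_\Delta$ with $\bar S_\Delta$.

**Lemma 2.2.1.** *Suppose that the singular fibers of an elliptic surface over $\mathbb P^1$ are $k+2$ fibers of types $\mathrm I^*_{n_p}$, with $n_p\ge1$ and $\sum n_p=6k$. Then the surface is $S_\Delta$ for some, not necessarily simplicial, triangulation $\Delta$.*

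*Proof.* The $j$-invariant has degree $6k$. The zeros of $j$ and $j-1$ lie under smooth fibers, so their orders are divisible by $3$ and $2$, respectively. Hence $j^{-1}\{0,1,\infty\}$ has at most $6k+2$ points. The Riemann–Hurwitz formula forces equality and leaves no other critical values. Thus $j$ comes from a triangulation $\Delta$.

The surface differs from $S_\Delta$ by a quadratic twist. Since the fiber types agree, this twist is unramified, hence trivial. ∎

A fiber $\mathrm I^*_n$, $n\ge1$, has four simple components. One of them meets $E$, and the one closest to it is called *near*. The components disjoint from $E$ span a negative definite $\mathbf D_{n+4}$, whose vector class is dual to the near component.

### 2.3. Threefolds and vector bundles

**Theorem 2.3.1** (Miyaoka [Mi]). *A smooth projective threefold with nef canonical class has $K\cdot c_2\ge0$, that is, $\chi(\mathcal O)\le0$.*

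**Theorem 2.3.2** (Mori [Mo]). *A smooth projective threefold whose canonical class is not nef has a contraction of relative Picard number one of one of the following kinds:*

1. *the blow-up of a smooth curve in a smooth projective threefold;*
2. *the contraction of a plane or an irreducible quadric to a point;*
3. *a conic bundle over a smooth projective surface;*
4. *a Fano fibration over a curve or a point.*

The contracted curves are numerically proportional. Hence they are proportional in $H_2(\,\cdot\,;\mathbb Q)$, since numerical and rational homological equivalence agree for curves.

**Theorem 2.3.3** (Bogomolov [Bo]). *A rank two bundle $\mathcal E$ with $c_1^2>4c_2$ on a smooth projective surface fits into an exact sequence*
$$0\to\mathcal M\to\mathcal E\to\mathcal M'\otimes\mathcal I_W\to0 .$$
*Here $\mathcal M,\mathcal M'$ are line bundles, $W$ is a finite subscheme, and $P=c_1(\mathcal M)-c_1(\mathcal M')$ is positive on every ample class. One has $P^2=c_1^2-4c_2+4\operatorname{length}W$.*

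## 3. The topology of the surface

### 3.1. The notation

Let $S=S_\Delta$, where $\Delta$ need not be simplicial yet. The lattice $\Lambda=H_2(S;\mathbb Z)=H^2(S;\mathbb Z)$ is unimodular of signature $(2k+1,10k+9)$. Let $F\in\Lambda$ be the class of a fiber.

Denote by $C_i$, $i\in I_0$, the section $E$ and all components of the singular fibers, and by $c_i$ their classes. These curves are smooth and rational, and their dual graph is a tree, which we root at $E$. Put $s_i=-c_i^2$, so that $s_i$ is $2$ or $k+1$. The classes $c_i$ are primitive and pairwise non-proportional.

The $c_i$ span a sublattice of signature $(1,10k+9)$. Its orthogonal complement $T$ is therefore positive definite of rank $2k$.

Let $\mathcal D_p$ be the lattice spanned by the components over $p$ that are disjoint from $E$, and let $\nu_p$ be its vector class. For $y\in F^\perp$, denote by $y_T\in T\otimes\mathbb Q$ and $y_p\in\mathcal D_p^*$ the orthogonal projections of $y$, and by $[y]_p\in\operatorname{discr}\mathcal D_p$ the class of $y_p$. Then
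$$y\cdot y'=y_T\cdot y'_T+\sum_py_p\cdot y'_p\qquad(y,y'\in F^\perp). \tag{3.1}$$

### 3.2. Twisted homology

Remove from the base a small disk $U_p$ about each pole. Let $B^\circ$ be what remains; it retracts to $\Gamma$. Let $S^\circ$ and $S_p$ be the parts of $S$ over $B^\circ$ and $\bar U_p$. Let $\mathcal H$ be the local system on $B^\circ$ formed by the first homology groups of the fibers.

In a suitable basis $a,b$, the monodromy $\mathfrak m_p$ about $p$ is
$$a\mapsto-a,\qquad b\mapsto-b-n_pa.$$
We call $\pm a$ the *vanishing cycle* at $p$.

Since $H_1(S_p)=0$, the group $H_2(S^\circ,\partial S^\circ)$ is the quotient of $\Lambda$ by the fiber components. The spectral sequence of $S^\circ\to B^\circ$ then gives
$$H_1(B^\circ,\partial B^\circ;\mathcal H)=F^\perp/\langle\text{fiber components}\rangle . \tag{3.2}$$
For the same reason, $H_1(\partial S_p)=H_2(S_p)^*/H_2(S_p)$. Taking torsion subgroups, we obtain
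$$H_0(\partial U_p;\mathcal H)=\operatorname{Coker}(\mathfrak m_p-1)=\operatorname{discr}\mathcal D_p. \tag{3.3}$$
The parts of a $2$-cycle inside and outside $S_p$ have opposite boundaries on $\partial S_p$. Hence the boundary map from (3.2) to (3.3) is $y\mapsto-[y]_p$.

**Lemma 3.2.1.** *Under (3.3), the vanishing cycle corresponds to $\nu_p$.*

*Proof.* Put $n=n_p$. If $n$ is odd, the group is $\mathbb Z/4$ and both elements have order two.

If $n$ is even, the group is $(\mathbb Z/2)a\oplus(\mathbb Z/2)b$. In a suitable coordinate $t$ on $U_p$, the surface $S_p$ is the twist by $\sqrt t$ of the family $\mathbb C^*/t^{n\mathbb Z}$. The rotation $t\mapsto e^{2\pi i/n}t$ lifts to an automorphism of $S_p$ preserving the section. This automorphism preserves the near component, so it fixes $\nu_p$. It acts on the group by $a\mapsto a$, $b\mapsto a+b$, and its only nonzero fixed element is $a$. ∎

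As $\mathfrak m_p-1$ is rationally invertible, (3.2) gives $H_1(\Gamma;\mathcal H\otimes\mathbb Q)=T\otimes\mathbb Q$. Under this identification, the class of $y\in F^\perp$ becomes $y_T$.

A twisted cycle $h$ on $\Gamma$ has three outgoing coefficients $h_{v,1},h_{v,2},h_{v,3}$ at each vertex $v$. We list them counterclockwise; their sum is zero. Degtyarev's formula [De, §4.3], obtained by shifting the cycle off itself, states that
$$h^2=\pm\sum_vh_{v,1}\cdot h_{v,2}. \tag{3.4}$$
The products on the right are taken in the fibers, and the sign depends only on orientation conventions.

### 3.3. An orthonormal basis

Let $m(v,p)$ be the number of corners of the triangle $v$ at the vertex $p$.

**Proposition 3.3.1.** *There are classes $\tau_v\in F^\perp$, one for each triangle, such that $[\tau_v]_p=m(v,p)\nu_p$ and the projections $z_v=(\tau_v)_T$ form an orthonormal basis of $T\otimes\mathbb Q$.*

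A similar sum of squares over triangles occurs in the super Weil–Petersson form of Penner and Zeitlin [PZ].

*Proof.* In a suitable oriented basis of $\mathcal H$, the period map sends the triangle $v$ onto the ideal triangle $(0,1,\infty)$. So the vanishing cycles $a_1,a_2,a_3$ at its corners, listed counterclockwise, can be signed so that
$$a_1+a_2+a_3=0,\qquad a_1\cdot a_2=a_2\cdot a_3=a_3\cdot a_1=\epsilon,$$
where $\epsilon=\pm1$ is independent of $v$.

Number the edges of $\Gamma$ at $v$ so that the $i$-th edge separates the corners $i$ and $i+1$. For a cycle $h$, write $h_{v,i}=u_ia_i+w_ia_{i+1}$. The cycle condition says that $u_i+w_{i-1}$ does not depend on $i$. Call this number $x_v(h)$. Substituting $u_i=x_v-w_{i-1}$, we find
$$h_{v,1}\cdot h_{v,2}=\epsilon(u_1u_2-u_1w_2+w_1w_2)=\epsilon x_v^2-\sum_{i=1}^3(u_ia_i)\cdot(w_ia_{i+1}).$$

The $i$-th term of the last sum is the product of the components of $h_{v,i}$ along the vanishing cycles to the right and to the left of the edge. At the other end of this edge, both components change sign and the two sides are interchanged. The product is skew-symmetric, so these terms cancel in (3.4). Since $T$ is positive definite, we conclude that
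$$h^2=\sum_vx_v(h)^2. \tag{3.5}$$

Now fix $v$. For each $i$, consider the closed path in $\Gamma$ that starts at the $i$-th corner of $v$ and goes once around the corresponding pole. Give it the coefficient $\frac12a_i$, transported along the path. It returns with coefficient $-\frac12a_i$, so its total outgoing coefficient at this corner is $a_i$. At every other corner the total is zero.

The sum $z_v$ of the three chains is therefore a cycle, with $x_v(z_v)=1$ and $x_{v'}(z_v)=0$ for $v'\ne v$. By (3.5), the $2k$ cycles $z_v$ are orthonormal.

Finally, push each of the three closed paths to $\partial B^\circ$. This shows that $z_v$ is homologous, relative to the boundary, to three segments joining $v$ to $\partial B^\circ$ with coefficients $a_1,a_2,a_3$. This relative cycle is integral, so by (3.2) it is represented by a class $\tau_v\in F^\perp$. Lemma 3.2.1 gives $[\tau_v]_p=m(v,p)\nu_p$. ∎

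**Corollary 3.3.2.** *The lattice $\Lambda$ and the classes $c_i$ determine the matrix $\bigl(m(v,p)\bmod2\bigr)$ up to a permutation of the triangles.*

*Proof.* The group
$$\Lambda_1=\{y\in F^\perp:[y]_p\in\{0,\nu_p\}\text{ for all }p\}$$
is determined by the data. By (3.1), its projection to $T\otimes\mathbb Q$ is an integral lattice. This lattice contains the unimodular lattice $\bigoplus\mathbb Zz_v$ of the same rank, so the two are equal. Thus the vectors $\pm z_v$ are recovered as its vectors of square one.

It remains to check that, for $y\in\Lambda_1$, the projection $y_T$ determines all classes $[y]_p$. Suppose that $y_T=0$. By [Sh], modulo the span of the $c_i$, the class $y$ is that of a torsion section $Q$. Since $y\in\Lambda_1$, this section meets each singular fiber in the identity component or the near component. Each fiber then contributes at most $1$ to the height formula of [Sh]. If $Q\ne E$, its height is at least
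$$2(k+1)-(k+2)>0,$$
which is impossible for a torsion section. Hence $Q=E$ and all $[y]_p$ vanish. ∎

### 3.4. Recognizing the surface

From now on, $\Delta$ is simplicial and $k\ge3$.

**Proposition 3.4.1.** *Let $S'$ be a smooth projective surface with $b_1(S')=0$. Suppose that there is an isometry $H^2(S';\mathbb Z)\cong\Lambda$ under which each $c_i$ is the class of an irreducible, possibly singular, rational curve $C_i'$. Then there is an isomorphism of $S'$ onto $S$ or $\bar S$ that takes $\bigcup C'_i$ to $\bigcup C_i$ and preserves the root of the tree.*

*Proof.* For each $p$, let $F'_p=\sum m_iC'_i$ be the divisor with the same multiplicities as the fiber of $S$ over $p$. These divisors are connected and pairwise disjoint. They are linearly equivalent, since they have the same class and $b_1(S')=0$. So they are fibers of a morphism $S'\to\mathbb P^1$. The curve corresponding to $E$ is a section. Let $g$ be the genus of a general fiber.

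Let $\delta_i$ be the arithmetic genus of a component $C_i'$ of $F'_p$. Adjunction gives $K_{S'}\cdot C_i'=2\delta_i$, hence $g-1=\sum m_i\delta_i\ge0$. Since $C_i'$ is rational, its Euler number is at least $2-\delta_i$. The $n_p+5$ components form a tree, so
$$e(F'_p)\ge2(n_p+5)-(g-1)-(n_p+4).$$
Thus the excess $e(F'_p)-(2-2g)$ is at least $n_p+5+g$. Every other fiber has nonnegative excess, and therefore
$$12k+12=e(S')\ge2(2-2g)+6k+(k+2)(5+g).$$

This inequality reads $k-2\ge(k-2)g$. Hence $g=1$, all $\delta_i$ vanish, and there are no other singular fibers. By Lemma 2.2.1, $S'=S_{\Delta'}$ for a triangulation $\Delta'$.

By Corollary 3.3.2, $\Delta'$ and $\Delta$ have the same matrix $m(v,p)\bmod2$. So each triangle of $\Delta'$ has three distinct vertices, the same as the corresponding triangle of $\Delta$. Two vertices of a triangle lie in exactly one other triangle, which forces the gluing of the sides. Thus $\Delta'$ is $\Delta$ or its mirror image. ∎

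## 4. The main theorem

### 4.1. The threefold $X_\Delta$

Call $C_i$ *even* or *odd* according to its distance from the root. Curves of the same parity are disjoint. Let $C_{\rm odd}$ be the sum of the odd curves.

Fix an ample divisor $L=\sum l_iC_i$ with the following properties:

1. the $l_i$ are positive, even, and invariant under all automorphisms of the rooted tree;
2. $L\cdot C_i\ge2s_i+3$ for all $i$;
3. $H^1(S,\mathcal O(L))=H^1(S,\mathcal O(L-C_{\rm odd}))=0$.

To find one, note that the $c_i$ span $\operatorname{NS}(S)\otimes\mathbb Q$ by the Hodge index theorem. Express an ample class in terms of the $C_i$, and add singular fibers until all coefficients are positive. Averaging over the automorphisms of the tree preserves positivity on each $C_i$. Every other curve meets $\bigcup C_i$, so the average is ample. A large multiple satisfies all three conditions.

Let $Y\to S$ be the $\mathbb P^1$-bundle obtained by adding a section $S_-$ at infinity to the total space of $\mathcal O(L)$. Let $S_+$ be the zero section. Lift the even curves to $S_-$ and the odd curves to $S_+$. The lifts $Z_i$ are pairwise disjoint.

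**Definition 4.1.1.** $X=X_\Delta$ is the blow-up of $Y$ along $\bigcup Z_i$.

The choice of $L$ is suppressed in the notation. The threefold $X$ is simply connected, and its cohomology is torsion free and concentrated in even degrees.

Put $H=[S_-]+\frac12L$, so that $2H=-K_{Y/S}$ and $4H^2=L^2$. Put $\beta_i=2H\cdot Z_i$. This is the self-intersection of $Z_i$ in the ruled surface over $C_i$. It equals $-L\cdot C_i$ for even curves and $L\cdot C_i$ for odd ones. In particular,
$$|\beta_i|\ge2s_i+3. \tag{4.1}$$

If $e_i$ are the exceptional classes, then
$$H^2(X;\mathbb Z)=\Lambda\oplus\mathbb ZH\oplus\bigoplus\mathbb Ze_i.$$
The normal bundle of $Z_i$ has degree $\beta_i-s_i$. So, for $y=x+y_0H+\sum y_ie_i$ with $x\in\Lambda$,
$$y^3=3y_0x^2+\tfrac14L^2y_0^3-3\sum y_i^2\bigl(c_i\cdot x+\tfrac12\beta_iy_0\bigr)+\sum(s_i-\beta_i)y_i^3. \tag{4.2}$$

Let $X'$ be as in Theorem 1.1.1. It is a threefold with $b_1=b_3=0$. If necessary, we compose the ring isomorphism with multiplication by $(-1)^r$ on $H^{2r}$ to make it preserve the orientation. We then identify $H^2(X';\mathbb Z)$, together with its cubic form, with $H^2(X;\mathbb Z)$.

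### 4.2. Classes of small rank

**Definition 4.2.1.** A sublattice $V\subset H^2(X;\mathbb Z)$ is *admissible* if
$$V=N\oplus\mathbb Zw\oplus\bigoplus_{i\in I}\mathbb Ze_i,\qquad w=H+u+\sum_{l\notin I}\varepsilon_le_l,$$
where

- $I\subset I_0$;
- $N\subset\Lambda$ is a unimodular sublattice of rank at least $3$ containing $c_i$ for all $i\in I$;
- $u\in\Lambda$ is orthogonal to $N$, and $\varepsilon_l\in\mathbb Z$.

We write elements of $V$ as $y=x+y_0w+\sum_{i\in I}y_ie_i$ with $x\in N$. Put $\kappa=\sum_{l\notin I}\varepsilon_l^2c_l$, and note that $\kappa\cdot c_i\ge0$ for $i\in I$. Formula (4.2) restricts to
$$y^3=3y_0x^2-3y_0^2\,\kappa\cdot x+w^3y_0^3-3\sum_{i\in I}y_i^2\bigl(c_i\cdot x+\tfrac12\beta_iy_0\bigr)+\sum_{i\in I}(s_i-\beta_i)y_i^3. \tag{4.3}$$
For $e\in V_{\mathbb R}$, let $q_e$ be the quadratic form $y\mapsto ey^2$ on $V_{\mathbb R}$.

**Lemma 4.2.2.** *If $e\ne0$, then $\operatorname{rank}q_e\ge2$. Equality holds exactly in the following two cases.*

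(a) *$e=a\in N_{\mathbb R}$ and $a\cdot c_i=0$ for all $i\in I$. Then*
$$q_e=y_0\bigl(2a\cdot x-(a\cdot\kappa)y_0\bigr).$$

(b) *$e=\alpha c_i+\mu e_i$ with $i\in I$ and $\mu\ne0$, and either $\alpha=0$, or else $i$ has no neighbors in $I$ and*
$$(\alpha+\mu)(s_i\alpha-\beta_i\mu)=(\kappa\cdot c_i)\mu^2. \tag{4.4}$$
*Then $q_e=(\alpha y_0-\mu y_i)(2c_i\cdot x+\ell)$, where $\ell$ is a linear form in $y_0,y_i$.*

*Proof.* If $e$ has a nonzero $w$-coordinate, then $q_e$ is nondegenerate on $N$, so its rank is at least $3$. Let therefore $e=a+\sum\mu_ie_i$. Differentiating (4.3) gives $q_e=2x\cdot\xi+Q$, where
$$\xi=y_0a-\sum\mu_iy_ic_i,$$
$$Q=-(a\cdot\kappa)y_0^2-\sum(a\cdot c_i)y_i^2+\sum\mu_iy_i\bigl((s_i-\beta_i)y_i-\beta_iy_0\bigr).$$
Both $\xi$ and $Q$ depend only on $y_0$ and the $y_i$. Hence
$$\operatorname{rank}q_e=2\operatorname{rank}\xi+\operatorname{rank}(Q|_{\ker\xi})\ge2.$$

The map $\xi$ has rank one in two situations. Either all $\mu_i$ vanish, or exactly one $\mu_i=\mu$ is nonzero and $a=\alpha c_i$.

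In the first, $\ker\xi=\{y_0=0\}$, and the vanishing of $Q$ on it gives (a). In the second, $\ker\xi$ is given by $(y_0,y_i)=(\mu t,\alpha t)$, and on it
$$Q=\alpha\bigl[(\alpha+\mu)(s_i\alpha-\beta_i\mu)-(\kappa\cdot c_i)\mu^2\bigr]t^2-\alpha\sum_{l\in I\smallsetminus i}(c_i\cdot c_l)y_l^2 .$$
This gives (b). ∎

### 4.3. Projectivity

**Lemma 4.3.1.** *The manifold $X'$ is projective, and $H$ is the class of a line bundle on $X'$.*

*Proof.* Apply Lemma 4.2.2 to $V=H^2(X;\mathbb Z)$. Every $i$ has a neighbor. So the real classes with $\operatorname{rank}q_e\le2$ form the union of $T_{\mathbb R}$ and the lines $\mathbb Re_i$.

The Hodge decomposition defines a circle action on $H^2(X';\mathbb R)$. It preserves the cubic form, and its fixed space is $H^{1,1}_{\mathbb R}$. As in Deligne's argument in [Vo], the circle must preserve $T_{\mathbb R}$ and each line $\mathbb Re_i$.

A circle acts trivially on any invariant real line. It therefore fixes each $e_i$ and both linear factors of $q_{e_i}$. It also fixes $y_0$, the common factor of the forms $q_t=2y_0(t\cdot x)$, $t\in T_{\mathbb R}$. Thus the functionals $y_0$, $y_i$, $c_i\cdot x$ are all fixed, and the subspace
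$$M=\{y:t\cdot x=0\text{ for all }t\in T\}$$
is invariant. These functionals separate the points of $M$, so $M\subset H^{1,1}_{\mathbb R}$. In particular, $H$ and $L$ are of type $(1,1)$.

Suppose that $H^{2,0}\ne0$. The real part of $H^{2,0}\oplus H^{0,2}$ lies in $T_{\mathbb R}$, and for a Kähler class $\omega$ the form $q_\omega$ is positive on it. On $\Lambda_{\mathbb R}$ we have $q_\omega(x)=y_0(\omega)x^2$, so $y_0(\omega)>0$. Then $q_\omega$ is positive definite on
$$\mathbb RL\oplus(T_{\mathbb R}\cap H^{1,1}).$$
By the Hodge index theorem, $T_{\mathbb R}\cap H^{1,1}=0$.

So $H^{1,1}_{\mathbb R}$ is either $M$ or all of $H^2(X';\mathbb R)$. Both are rational subspaces, and Kodaira's embedding theorem applies. ∎

### 4.4. Contractions

We regard the class of a curve as a linear functional on $H^2$.

**Proposition 4.4.1.** *There is a sequence $X'=X_0\to X_1\to\dots\to X_n$ of smooth projective threefolds, in which each map is the blow-up of a smooth rational curve $Z$. Every lattice $H^2(X_r;\mathbb Z)$ is admissible, with data $N_r,I_r$. Each map $X_r\to X_{r+1}$, with exceptional class $e$, is of one of two types:*

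(a) *$N_r=N_{r+1}\oplus\mathbb Ze$, $I_{r+1}=I_r$, and $[Z]=\pm y_0$;*

(b) *$N_{r+1}=N_r$, $I_{r+1}=I_r\smallsetminus i$, $e\in\pm e_i+\mathbb Zc_i$, and $Z\cdot x=c_i\cdot x$ for $x\in N_r$.*

*Furthermore, $I_n=\varnothing$, and $X_n$ is a $\mathbb P^1$-bundle over a smooth projective surface $B_n$ with $H^2(B_n;\mathbb Z)=N_n$. For some $\eta=\pm1$, the class of its fiber is $\eta y_0$, and the intersection form of $B_n$ is $\eta$ times that of $N_n$.*

*Proof.* Suppose that $X_r$ has been constructed, with admissible lattice $V$ and data $N,I,w$. It has $b_1=b_3=0$, so $\chi(\mathcal O)=1+h^{2,0}>0$. By Theorem 2.3.1, it has a contraction of one of the four kinds in Theorem 2.3.2.

In kind 2, the restriction of $V_{\mathbb Q}$ to the exceptional divisor has rank one. Then $\operatorname{rank}q_e\le1$, contrary to Lemma 4.2.2. In kind 4, we have $h^{2,0}=0$ and hence $b_2\le2$, whereas $\operatorname{rank}V\ge4$. Two kinds remain.

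*Kind 1.* The center $Z$ is rational because $b_3(X_r)=0$. Let $f$ be the class of a fiber of the exceptional divisor. Then $f(e)=-1$ and $H^2(X_{r+1};\mathbb Z)=\ker f$. The usual formulas for a blow-up give
$$q_e=2fg,\qquad\text{where}\quad g|_{\ker f}=[Z],\quad g(e)=-\tfrac12e^3. \tag{4.5}$$
We compare this factorization with those of Lemma 4.2.2.

Suppose first that $e=a$ is as in case (a). Since $f(a)\ne0$, the factor proportional to $y_0$ is $g$. The vector $a$ is primitive and $N$ is unimodular, so $f|_N=\lambda\,a\cdot x$ with $\lambda\in\mathbb Z$. Now $f(a)=-1$ gives $a\cdot a=\pm1$ and $[Z]=-(a\cdot a)y_0$.

The lattice $\ker f$ is obtained by replacing $N$ with $N\cap a^\perp$ and $w$ with $w+f(w)a$. To check the rank condition, push the centers of all previous steps of type (a) forward to $X_{r+1}$. The classes $y_0$ and $-y_0$ cannot both be effective, so all vectors $a$ removed so far have the same square. They span a definite sublattice of $\Lambda$, whose orthogonal complement has rank at least $2k+1$. Thus $\ker f$ is admissible.

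Suppose next that $e=\alpha c_i+\mu e_i$ is as in case (b). Here $\alpha,\mu$ are coprime integers. Write $s=s_i$ and $\beta=\beta_i$. We claim that the factor proportional to $\alpha y_0-\mu y_i$ is $f$.

Assume that it is $g$. Then $f|_N=\lambda\,c_i\cdot x$ with a nonzero integer $\lambda$, and $g=(\alpha y_0-\mu y_i)/\lambda$. Computing $e^3$ from (4.3) and from (4.5), we get
$$\mu^2\bigl(3s\alpha+(s-\beta)\mu\bigr)=2\mu^2/\lambda .$$
Put $t=s\alpha/\mu$ and $\theta=3t+s-\beta$. The last equation gives $|\theta|\le2$. If $\alpha=0$, this contradicts (4.1). If $\alpha\ne0$, then (4.4) gives $(t+s)(t-\beta)\ge0$. However,
$$3(t+s)=\theta+\beta+2s,\qquad 3(t-\beta)=\theta-2\beta-s,$$
and by (4.1) these numbers are nonzero and have opposite signs. This proves the claim.

Since $f$ is integral and $f(e)=-1$, we conclude that $\mu=\pm1$ and $f=\alpha y_0-\mu y_i$. Hence $g|_N=c_i\cdot x$. The lattice $\ker f$ is obtained by deleting $i$ from $I$ and replacing $w$ with $w+\alpha\mu e_i$, so it is admissible.

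*Kind 3.* Each step of kind 1 decreases $b_2$, so we eventually reach a conic bundle $\pi\colon X_n\to B_n$. Let $f$ be the class of a fiber. All holomorphic $2$-forms come from $B_n$, and the relative Picard number is one. Hence $\pi^*H^2(B_n;\mathbb Q)=\ker f$.

The cubic form vanishes on this hyperplane, so $f$ divides (4.3). As a polynomial in $x$, the form (4.3) has leading part $3y_0x^2$, and $x^2$ is irreducible because $\operatorname{rank}N\ge3$. Hence $f=\eta y_0$ for an integer $\eta$. Since $y_0$ divides (4.3), we have $I=\varnothing$.

The fibers of $\pi$ are connected and simply connected. The Leray spectral sequence gives an exact sequence
$$0\to H^2(B_n;\mathbb Z)\to H^2(X_n;\mathbb Z)\to H^0(B_n;R^2\pi_*\mathbb Z),$$
whose last term is torsion free. So $H^2(B_n;\mathbb Z)=N$. By (4.3), the form of $N$ is $\eta$ times that of $B_n$. Both forms are unimodular, so $\eta=\pm1$.

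A line in a singular fiber would have the non-integral class $\frac12f$. Hence $\pi$ is smooth. ∎

### 4.5. The base surface

**Proposition 4.5.1.** *There is a flat morphism $\pi'\colon X'\to S'$ onto a smooth surface, with fiber class $y_0$, such that $H^2(S';\mathbb Z)$ pulls back to $\Lambda$ and $S'$ satisfies the hypotheses of Proposition 3.4.1. Locally over $S'$, the threefold $X'$ is obtained from a $\mathbb P^1$-bundle by successively blowing up one section over each curve $C_i'$ through the given point.*

*Proof.* Going back along the sequence of Proposition 4.4.1, we construct flat morphisms $X_r\to B_r$ with $H^2(B_r;\mathbb Z)=N_r$ and fiber class $\eta y_0$.

For a step of type (b), put $B_r=B_{r+1}$. The push-forward of $Z$ has the primitive class $\eta c_i$. So $Z$ maps birationally onto an irreducible rational curve $C_i'$ of this class. All fibers remain one-dimensional, so the new morphism is flat. The fibers over $C'_i$ become reducible.

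For a step of type (a), the curve $Z$ lies in a fiber. Both are effective and their classes agree up to sign, so $Z$ is the whole fiber over some point. Let $B_r$ be the blow-up of $B_{r+1}$ at this point. By flatness, $X_r=X_{r+1}\times_{B_{r+1}}B_r$. The fiber $Z$ is irreducible, so the point lies on none of the curves $C_i'$ constructed so far. These curves therefore keep their classes.

Put $S'=B_0$. It has $b_1=0$, and all $c_i$ are algebraic classes on it. Their span has signature $(1,10k+9)$ in $\Lambda$, so $\eta=1$ by the Hodge index theorem.

Proposition 3.4.1 now applies. In particular, each $C_i'$ is smooth, and the center over it maps onto it isomorphically. ∎

By Proposition 3.4.1, $S'$ is isomorphic to $S$ or $\bar S$. The isomorphism induces an automorphism of the rooted tree, so it preserves the divisor $L$ and the parity of the curves. It remains to show that $X'$ is the threefold constructed from $S'$ as in Subsection 4.1.

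### 4.6. End of the proof of Theorem 1.1.1

**Lemma 4.6.1.** *The threefold $X'$ is the blow-up of a projective bundle $Y'=\mathbb P(\mathcal E)\to S'$ along pairwise disjoint sections $Z_i'$ over the curves $C_i'$. One has $c_1^2(\mathcal E)-4c_2(\mathcal E)=L^2$, and $Z_i'$ has self-intersection $\beta_i$ in the ruled surface over $C_i'$.*

*Proof.* The preimage of $C_i'$ has two prime components, whose classes add up to $c_i$. By Proposition 4.4.1(b), both classes lie in $\pm e_i+\mathbb Zc_i$.

Consider an intersection point of $C_i'$ and $C_l'$, and suppose that the section over $C_i'$ is blown up first. The fiber over this point becomes a union of two lines, one in each component over $C'_i$. The preimage of $C_l'$ is then a smooth surface, and a section over $C_l'$ meets exactly one of the two lines.

Let $G_i$ be the component over $C_i'$ that contains the other line. Let $G_l$ be the exceptional divisor of the second blow-up. These divisors are disjoint, and near our point each is a $\mathbb P^1$-bundle over its curve. Let $\varphi_i,\varphi_l$ be the classes of their fibers, and let $\varphi$ be the class of a fiber of $\pi'$. In $H^4(X')$ we have
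$$G_iG_l=0,\qquad G_ic_l=\varphi_i,\qquad c_iG_l=\varphi_l,\qquad c_ic_l=\varphi .$$
Intersecting with $G_i$ and $G_l$ shows that $\varphi_i,\varphi_l,\varphi$ are linearly independent.

Write $\pm e_i=G_i+\alpha_ic_i$ and $\pm e_l=G_l+\alpha_lc_l$. Since $e_ie_l=0$, we get
$$\alpha_l\varphi_i+\alpha_i\varphi_l+\alpha_i\alpha_l\varphi=0,$$
so $\alpha_i=\alpha_l=0$.

Only one component over $C_i'$ can have class $\pm e_i$. Hence $G_i$ is the same for all neighbors of $i$. The divisors $G_i$ are therefore pairwise disjoint $\mathbb P^1$-bundles over the curves $C_i'$. Contracting them along their rulings gives, locally over $S'$, either the original $\mathbb P^1$-bundle or an elementary transform of it. We obtain a $\mathbb P^1$-bundle $Y'\to S'$ with disjoint centers $Z_i'$.

By (4.2), $\varphi_i=\pm e_ic_l$ is the functional $\mp y_i$. So $H^2(Y';\mathbb Z)=\Lambda\oplus\mathbb ZH$. The line bundle of class $H$ descends to $Y'$ and has degree one on the fibers. Hence $Y'=\mathbb P(\mathcal E)$ for a rank two bundle $\mathcal E$.

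The class $-K_{Y'/S'}$ has the form $2H+x$ with $x\in\Lambda$, and its square is the pull-back of $c_1^2-4c_2$. As $4H^2=L^2$, this forces $x=0$ and $c_1^2-4c_2=L^2$. Finally, the self-intersection of $Z'_i$ in the ruled surface is
$$-K_{Y'/S'}\cdot Z_i'=-2He_i^2=\beta_i.\qquad∎$$

We can now identify $\mathcal E$. Write the ruled surface over $C_i'$ as the Hirzebruch surface $\mathbb F_{d_i}$. A section of it has self-intersection $-d_i$ or at least $d_i$. Hence
$$d_i\le|\beta_i|=L\cdot C_i'.$$

Since $L^2>0$, Theorem 2.3.3 applies to $\mathcal E$. The map $\mathcal M\to\mathcal E$ vanishes at finitely many points, so it is nonzero on each $C_i'$. This gives $P\cdot C_i'\le d_i\le L\cdot C'_i$. All $l_i$ are positive, and therefore
$$0<P\cdot L\le L^2,\qquad P^2=L^2+4\operatorname{length}W.$$
The Hodge index inequality $(P\cdot L)^2\ge P^2L^2$ now forces $W=\varnothing$ and $P=L$.

The extension splits because $H^1(S',\mathcal O(L))=0$. Thus $Y'$ is the total space of $\mathcal O(L)$ completed by a section $S_-$, and $d_i=|\beta_i|$.

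If $C_i'$ is even, then $Z_i'$ is the negative section of $\mathbb F_{d_i}$, so it lies in $S_-$. If $C_i'$ is odd, then $Z_i'$ has self-intersection $d_i$ and is disjoint from $S_-$. It is thus the graph of a section of $\mathcal O(L)|_{C'_i}$.

Since $H^1(S',\mathcal O(L-C_{\rm odd}))=0$, these sections extend to a single section of $\mathcal O(L)$ over $S'$. Subtracting it fiberwise is an automorphism of $Y'$ that fixes $S_-$ and moves all odd centers into $S_+$. Hence $X'\cong X$ or $X'\cong\bar X$. ∎

## 5. Example: a prescribed field of moduli

### 5.1. The triangulation

We adapt Lenstra's argument for plane trees, see [Sn]. Write $K=\mathbb Q(\theta)$ with $\theta\ne0,1$, and put
$$f_\theta(t)=\int_0^tu^3(u-1)^2(u-\theta)\,du .$$
By Belyi's lemma [Be], there is a nonconstant polynomial $f\in\mathbb Q[t]$ such that all finite critical values of $\gamma=f\circ f_\theta$ lie in $\{0,1\}$. Let
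$$J(t)=\frac{4(t^2-t+1)^3}{27t^2(t-1)^2},\qquad j=J\circ J\circ\gamma\in K(t).$$

**Lemma 5.1.1.** *The map $j$ corresponds to a simplicial triangulation $\Delta$.*

*Proof.* The map $J$ corresponds to the triangulation by the two half planes, with vertices $0,1,\infty$. Hence $J\circ J$ corresponds to the preimage of this triangulation under $J$. This is the double pyramid with apexes $e^{\pm\pi i/3}$ over the hexagon
$$-1,\ 0,\ \tfrac12,\ 1,\ 2,\ \infty.$$
The map $\gamma$ is branched only over $0,1,\infty$. So $j$ corresponds to the preimage $\Delta$ of the double pyramid under $\gamma$.

There are no loops in $\Delta$, as there are none in the pyramid. Two edges with the same ends would have the same image, so $\gamma$ would be ramified at both ends. This is impossible, because $0,1,\infty$ are pairwise non-adjacent. Finally, two triangles with the same three sides would make up the whole sphere. ∎

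**Lemma 5.1.2.** *If $j^\sigma\circ g=j$ for a Möbius transformation $g$, then $\sigma\theta=\theta$.*

*Proof.* The pole of $j$ at $\infty$ has order $4\deg\gamma$. Every other pole has order $6$ or $4m$, where $m<\deg\gamma$ is a local degree of $\gamma$. The same holds for $j^\sigma$. So $g$ fixes $\infty$ and is affine.

Put $\Phi=J\circ J\circ f\in\mathbb Q(t)$. The polynomials $u=f_{\sigma\theta}\circ g$ and $w=f_\theta$ satisfy $\Phi(u)=\Phi(w)$. Near infinity, write $\Phi=\psi^m$, where $\psi$ has a simple pole. Then $\psi(u)=\zeta\psi(w)$ for a root of unity $\zeta$, so
$$u=\zeta w+c+O(1/w)$$
for a constant $c$. The polynomial $u-\zeta w-c$ tends to zero at infinity, hence vanishes.

Comparing the zeros of $u'$ and $w'$ with their multiplicities, we find $g(0)=0$, $g(1)=1$ and $g(\theta)=\sigma\theta$. Thus $g$ is the identity and $\sigma\theta=\theta$. ∎

### 5.2. Proof of Theorem 1.2.1 and Corollary 1.2.2

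Let $\Delta$ be as in Lemma 5.1.1. We have $j/(j-1)=cA^3/B^2$, where $c\in K$ and $A,B$ are forms over $K$. In (2.1), take $g_2=27cA$ and $g_3=27cB$, and choose $d$ over $K$. Then $S_\Delta$ and its section are defined over $K$.

The Galois group of $K$ permutes the curves $C_i$ by automorphisms of the rooted tree. It therefore preserves $L$ and the parity of the curves. Hence $X_\Delta$ is defined over $K$.

Suppose that $X_\Delta^\sigma\cong X_\Delta$. The surface $S_\Delta$ is minimal of Kodaira dimension one, so $X_\Delta\to S_\Delta$ is the maximal rationally connected fibration. It follows that $S_\Delta^\sigma\cong S_\Delta$. The elliptic fibration is unique, so $j^\sigma\circ g=j$ for some Möbius transformation $g$. By Lemma 5.1.2, $\sigma$ fixes $K$. This proves Theorem 1.2.1.

For the corollary, assume (1). Let $K$ be any finite Galois extension of $\mathbb Q$, and take $X_\Delta$ as in Theorem 1.2.1. By Theorem 1.1.1, either $X_\Delta$ or $\bar X_\Delta$ has a model over $\Bbbk$. Since $K$ is stable under complex conjugation, every automorphism of $\mathbb C$ over $\Bbbk$ fixes $K$ pointwise. Hence $K\subset\Bbbk$, which proves (2).

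Conversely, any smooth projective variety is a fiber of a smooth projective family over an irreducible variety defined over $\bar{\mathbb Q}$. By Ehresmann's theorem, it is diffeomorphic to the fiber over a $\bar{\mathbb Q}$-point. So (2) implies (1). ∎

## References

[BCG] I. Bauer, F. Catanese, F. Grunewald, *Faithful actions of the absolute Galois group on connected components of moduli spaces*, Invent. Math. 199 (2015).

[Be] G. V. Belyi, *On Galois extensions of a maximal cyclotomic field*, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact complex surfaces*, 2nd ed., Springer, 2004.

[Bo] F. A. Bogomolov, *Holomorphic tensors and vector bundles on projective manifolds*, Izv. Akad. Nauk SSSR Ser. Mat. 42 (1978).

[Br] E. Brieskorn, *Ein Satz über die komplexen Quadriken*, Math. Ann. 155 (1964).

[Ca] F. Catanese, *Fibred surfaces, varieties isogenous to a product and related moduli spaces*, Amer. J. Math. 122 (2000).

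[Ch] F. Charles, *Conjugate varieties with distinct real cohomology algebras*, J. Reine Angew. Math. 630 (2009).

[CT] P. Cascini, L. Tasin, *On the Chern numbers of a smooth threefold*, Trans. Amer. Math. Soc. 370 (2018).

[De] A. Degtyarev, *Transcendental lattice of an extremal elliptic surface*, arXiv:0907.1809.

[GJ] G. González-Diez, A. Jaikin-Zapirain, *The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces*, Proc. London Math. Soc. 111 (2015).

[HK] F. Hirzebruch, K. Kodaira, *On the complex projective spaces*, J. Math. Pures Appl. 36 (1957).

[LW] A. Libgober, J. Wood, *Uniqueness of the complex structure on Kähler manifolds of certain homotopy types*, J. Differential Geom. 32 (1990).

[Mi] Y. Miyaoka, *The Chern classes and Kodaira dimension of a minimal variety*, Adv. Stud. Pure Math. 10 (1987).

[Mo] S. Mori, *Threefolds whose canonical bundles are not numerically effective*, Ann. of Math. 116 (1982).

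[PR] A. Parusiński, G. Rond, *Algebraic varieties are homeomorphic to varieties defined over number fields*, Comment. Math. Helv. 95 (2020).

[PZ] R. C. Penner, A. M. Zeitlin, *Decorated super-Teichmüller space*, J. Differential Geom. 111 (2019).

[Sc] S. Schreieder, *Multiplicative sub-Hodge structures of conjugate varieties*, Forum Math. Sigma 2 (2014).

[Se] J.-P. Serre, *Exemples de variétés projectives conjuguées non homéomorphes*, C. R. Acad. Sci. Paris 258 (1964).

[Sh] T. Shioda, *On the Mordell–Weil lattices*, Comment. Math. Univ. St. Pauli 39 (1990).

[Si] Y.-T. Siu, *The complex-analyticity of harmonic maps and the strong rigidity of compact Kähler manifolds*, Ann. of Math. 112 (1980).

[Sm] I. Shimada, *Non-homeomorphic conjugate complex varieties*, Adv. Stud. Pure Math. 56 (2009).

[Sn] L. Schneps, *Dessins d'enfants on the Riemann sphere*, in: The Grothendieck theory of dessins d'enfants, London Math. Soc. Lecture Note Ser. 200, 1994.

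[ST] S. Schreieder, L. Tasin, *Kähler structures on spin 6-manifolds*, Math. Ann. 373 (2019).

[Vo] C. Voisin, *On the homotopy types of compact Kähler and complex projective manifolds*, Invent. Math. 157 (2004).

[Ya] S.-T. Yau, *Calabi's conjecture and some new results in algebraic geometry*, Proc. Nat. Acad. Sci. USA 74 (1977).
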